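\documentclass[11pt]{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm,mathtools}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclarePairedDelimiter\ceil{\lceil}{\rceil}
\DeclarePairedDelimiter\floor{\lfloor}{\rfloor}
\newcommand{\area}{\mathrm{Area}}

\begin{document}

\title[The first eigenvalue from one holomorphic section]{The first eigenvalue of an orientable surface from one holomorphic section}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Karpukhin and Vinokurov improved the Yang--Yau bound for the first Laplace eigenvalue of an orientable surface of genus $\gamma$ by balancing perturbed holomorphic curves in $\mathbb{CP}^n$. We give a short proof of a stronger inequality, $\lambda_1\area\leqslant 2\pi(\floor{5\gamma/3}+9)$. It uses a single test function, the squared norm of a holomorphic section of a line bundle. No center of mass argument is needed, and Riemann--Roch replaces Brill--Noether theory. A small variation of the proof gives the sharp growth rate $\pi\gamma$ for large genus.
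\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Yang--Yau inequality and its improvements}
Throughout, $\Sigma_\gamma$ is a closed connected orientable surface of genus $\gamma$. For a Riemannian metric $g$, let $\lambda_1(\Sigma_\gamma,g)$ be the smallest positive eigenvalue of the non-negative Laplacian $\Delta_g$, and set
$$
\Lambda_1(\Sigma_\gamma)=\sup_g\lambda_1(\Sigma_\gamma,g)\,\area(\Sigma_\gamma,g).
$$
Hersch~\cite{Hersch} showed that $\Lambda_1(\Sigma_0)=8\pi$. Yang and Yau~\cite{YY} extended his method to all genera. In the form noted in~\cite{ESI}, their inequality reads
\begin{equation}\label{YY:ineq}
\Lambda_1(\Sigma_\gamma)\leqslant 8\pi\floor*{\frac{\gamma+3}{2}}.
\end{equation}
Ros~\cite{Ros3} improved~\eqref{YY:ineq} for $\gamma=3$. Building on his construction, Karpukhin and Vinokurov~\cite[Theorem 1.1]{KV} proved that for every $\gamma$
\begin{equation}\label{KV:ineq}
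\Lambda_1(\Sigma_\gamma)\leqslant\frac{2\pi}{13-\sqrt{15}}\left(\gamma+\big(33-4\sqrt{15}\big)\ceil*{\frac{5\gamma}{6}}+4\big(41-5\sqrt{15}\big)\right),
\end{equation}
and in particular that
\begin{equation}\label{KV2:ineq}
\Lambda_1(\Sigma_\gamma)<8\pi(0.43\gamma+2.86).
\end{equation}
Later Ros~\cite{RosLarge} refined the same method and obtained
\begin{equation}\label{Ros:ineq}
\pi\leqslant\limsup_{\gamma\to\infty}\frac{\Lambda_1(\Sigma_\gamma)}{\gamma}\leqslant 4(3-\sqrt5)\pi\approx 3.056\pi,
\end{equation}
where the lower bound is due to Hide and Magee~\cite{HM}.

\subsection{Main results}
The purpose of this note is to give a simple proof of~\eqref{KV:ineq}. The argument yields a slightly better bound.

\begin{theorem}\label{th:main}
For every $\gamma\geqslant0$ one has
\begin{equation}\label{main:ineq}
\Lambda_1(\Sigma_\gamma)\leqslant 2\pi\left(\floor*{\frac{5\gamma}{3}}+9\right).
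\end{equation}
The right-hand side is strictly smaller than those of~\eqref{KV:ineq} and~\eqref{KV2:ineq}. In particular, both of these inequalities hold for all $\gamma$.
\end{theorem}

Like~\eqref{KV:ineq}, this bound is not the best available one in low genus, where~\eqref{YY:ineq} or the other estimates of~\cite{KV,Ros3} can be smaller. In large genus, changing one exponent in the proof closes the gap in~\eqref{Ros:ineq}. To our knowledge this result is new.

\begin{theorem}\label{th:limit}
One has $\displaystyle\lim_{\gamma\to\infty}\Lambda_1(\Sigma_\gamma)/\gamma=\pi$.
\end{theorem}

\subsection{Sketch of the proof}
The proofs in~\cite{KV,RosLarge} have three ingredients. Brill--Noether theory provides a holomorphic curve of low degree in $\mathbb{CP}^n$. The curve is pushed along its mean curvature vector in the space of Hermitian matrices, and the energy of the new map is computed from the Gauss equation and a branched Gauss--Bonnet formula. Finally, a topological degree argument extending that of Bourguignon, Li and Yau~\cite{BLY} balances the map, so that its coordinates have mean zero.

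We use none of these. Normalize the area to be $1$, and give a line bundle $L$ of degree $d$ a Hermitian metric of constant curvature. For \emph{every} non-zero holomorphic section $s$, the function $u=|s|^2$ then satisfies $\int|\nabla u|^2=2\pi d\int u^2$. Its mean is not zero, but subtracting the mean costs little if $\int u^2$ is much larger than $(\int u)^2$. A dimension count provides such a section: the ratio of these two quantities can be made at least $h^0(L)^2/h^0(L^2)$. Riemann--Roch does the rest.

The identity for $u$ is a version of Carlen's identity for entire functions~\cite{Carlen}, which Bodmann~\cite[Lemma 4.5]{Bodmann} carried over to the round sphere. For hyperbolic metrics, Kravchuk, Maz\'a\v{c} and Pal~\cite{KMP} and Bonifacio~\cite{Bonifacio} bounded $\lambda_1$ by using identities for quartic integrals of holomorphic differentials. Our argument is related to theirs, but it applies to an arbitrary metric, since we prescribe the curvature of the bundle and not that of the surface. The dimension count uses the classical extremal property of the Bergman function. It is an analogue of the familiar bound $|A|^4/|A+A|$ from below for the additive energy of a finite set $A$.

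\subsection*{Organization of the paper}
Section~\ref{sec:bundles} bounds $\lambda_1$ in terms of a line bundle. In Section~\ref{sec:main} we choose the bundle and complete the proof of Theorem~\ref{th:main}. Section~\ref{sec:large}, which is not needed for Theorem~\ref{th:main}, proves Theorem~\ref{th:limit}.

\section{Eigenvalue bounds from holomorphic line bundles}\label{sec:bundles}

Fix a metric $g$ on $\Sigma=\Sigma_\gamma$. As $\lambda_1\area$ is scale invariant, we assume that $\area(\Sigma,g)=1$. All integrals are over $\Sigma$ with respect to $dv_g$. The metric and an orientation make $\Sigma$ a Riemann surface. Let $L$ be a holomorphic line bundle of degree $d$ on $\Sigma$. We write $H^0(L)$ for its space of holomorphic sections and $h^0(L)$ for the dimension of this space, which we assume to be positive.

\subsection{The energy of a section}
Take any smooth Hermitian norm on $L$. If $\sigma$ is a local holomorphic section without zeros, then $\kappa=\Delta_g\log|\sigma|$ does not depend on $\sigma$. The form $\frac1{2\pi}\kappa\,dv_g$ is the first Chern form, so $\int\kappa=2\pi d$; see~\cite[Chapter 1]{GH}. We can therefore solve $\Delta_g\varphi=2\pi d-\kappa$ and multiply the norm by $e^\varphi$. For the new norm, which we use from now on, every $s\in H^0(L)$ satisfies
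\begin{equation}\label{eq:curvature}
\Delta_g\log|s|=2\pi d\qquad\text{wherever } s\ne0.
\end{equation}
The bundle $L^2=L\otimes L$ carries the induced norm, so that $|s^2|=|s|^2$. We put $\|s\|^2=\int|s|^2$.

\begin{lemma}\label{lem:energy}
Let $s\in H^0(L)$ be non-zero and let $u=|s|^2$. Then
$$
\int|\nabla u|^2=2\pi d\int u^2.
$$
\end{lemma}

\begin{proof}
Wherever $u>0$, the chain rule gives
\begin{equation}\label{eq:chain}
\tfrac12\Delta_g(u^2)=u^2\Delta_g\log u-2|\nabla u|^2.
\end{equation}
By~\eqref{eq:curvature}, this says that $\frac12\Delta_g(u^2)=4\pi d\,u^2-2|\nabla u|^2$. Since $u$ is smooth and has finitely many zeros, the last identity holds on all of $\Sigma$. Integrate it.
\end{proof}

\subsection{A concentrated section}
Let $s_1,\dots,s_{h^0(L)}$ be an orthonormal basis of $H^0(L)$. The \emph{Bergman function} $\rho_L=\sum_i|s_i|^2$ satisfies
\begin{equation}\label{eq:Bergman}
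\int\rho_L=h^0(L),\qquad \rho_L(x)=\max_{\|s\|=1}|s(x)|^2.
\end{equation}
The second formula is the Cauchy--Schwarz inequality, with its equality case, for $s(x)=\sum_ic_is_i(x)$. The same formulas hold for $L^2$.

\begin{lemma}\label{lem:concentration}
There is $s\in H^0(L)$ with $\|s\|=1$ and
$$
\int|s|^4\geqslant\frac{h^0(L)^2}{h^0(L^2)}.
$$
\end{lemma}

\begin{proof}
Let $M$ be the maximum of $\int|s|^4$ on the unit sphere of $H^0(L)$. If $\|s\|=1$, then~\eqref{eq:Bergman}, applied to $s^2\in H^0(L^2)$, gives
$$
|s(x)|^4\leqslant\rho_{L^2}(x)\int|s|^4\leqslant M\rho_{L^2}(x).
$$
Maximizing over $s$ for each $x$, we get $\rho_L^2\leqslant M\rho_{L^2}$. Hence
\[
h^0(L)^2=\left(\int\rho_L\right)^2\leqslant\int\rho_L^2\leqslant M\,h^0(L^2).\qedhere
\]
\end{proof}

\subsection{Upper bound on $\lambda_1$}

\begin{theorem}\label{th:bundle}
Let $L$ have degree $d$, and suppose that $h^0(L)\geqslant N\geqslant1$ and $h^0(L^2)=R$. Then
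$$
\left(1-\frac{R}{N^2}\right)\lambda_1(\Sigma,g)\,\area(\Sigma,g)\leqslant2\pi d.
$$
\end{theorem}

\begin{proof}
Let $u=|s|^2$ with $s$ as in Lemma~\ref{lem:concentration}. Then $\int u=1$ and $M=\int u^2\geqslant N^2/R$. The function $u-1$ has mean zero, so the variational characterization of $\lambda_1$ and Lemma~\ref{lem:energy} give
$$
\lambda_1(M-1)=\lambda_1\int(u-1)^2\leqslant\int|\nabla u|^2=2\pi d\,M.
$$
Divide by $M$ and use $1/M\leqslant R/N^2$.
\end{proof}

\begin{remark}
For $\gamma=0$ and $(d,N,R)=(1,2,3)$ this is Hersch's bound $8\pi$. For the canonical bundle in genus $2$ one has $(d,N,R)=(2,2,3)$, and the bound is $16\pi$, which is also sharp~\cite{NS}.
\end{remark}

\section{The proof of the main theorem}\label{sec:main}

We use the Riemann--Roch theorem~\cite[Chapter 2]{GH} in the following form. A line bundle $L$ of degree $d$ has $h^0(L)\geqslant d-\gamma+1$, with equality if $d>2\gamma-2$. The canonical bundle $K$ has degree $2\gamma-2$, and $h^0(K)=\gamma$.

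\begin{lemma}\label{lem:RR}
Let $N\geqslant2$. Every compact Riemann surface of genus $\gamma$ carries a line bundle $L$ with $h^0(L)\geqslant N$ whose invariants $d=\deg L$ and $R=h^0(L^2)$ are
\begin{enumerate}
\item[(a)] $d=\gamma+N-1$ and $R=\gamma+2N-1$.
\end{enumerate}
If $N\leqslant\gamma$, it also carries one with $h^0(L)\geqslant N$ and
\begin{enumerate}
\item[(b)] $d=\gamma+N-2$ and $R=\gamma+2N-3$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), any bundle of this degree has $h^0(L)\geqslant N$. In (b), fix a point $x$ and take $L=K(-(\gamma-N)x)$. Its sections are the holomorphic $1$-forms vanishing to order at least $\gamma-N$ at $x$. This imposes $\gamma-N$ linear conditions on a space of dimension $\gamma$, so $h^0(L)\geqslant N$. In both cases $2d>2\gamma-2$, and so $R=2d-\gamma+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We apply Theorem~\ref{th:bundle} to an arbitrary metric $g$.

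\smallskip
{\bf Case 1: $\gamma\leqslant3$.} Use (a) with $N=5$. Then $d=\gamma+4$ and $R=\gamma+9<N^2/2$. Hence $\Lambda_1(\Sigma_\gamma)\leqslant2\pi(2\gamma+8)$, and $2\gamma+8\leqslant\floor{5\gamma/3}+9$ for $\gamma\leqslant3$.

\smallskip
{\bf Case 2: $\gamma\geqslant4$.} Use (b) with $N=\floor{2\gamma/3}+2\leqslant\gamma$. Then $d=\floor{5\gamma/3}$. Since $2\gamma\leqslant3N-4$,
\begin{align*}
R(d+9)&=(\gamma+2N-3)(\gamma+N+7)\\
&\leqslant\frac{(7N-10)(5N+10)}{4}=9N^2-\frac{(N-10)^2}{4}\leqslant 9N^2.
\end{align*}
Thus $1-R/N^2\geqslant d/(d+9)$, and $\Lambda_1(\Sigma_\gamma)\leqslant2\pi(d+9)$. This proves~\eqref{main:ineq}.

\smallskip
It remains to compare the bounds. Since $\ceil{5\gamma/6}\geqslant5\gamma/6$, the expression in the large parentheses in~\eqref{KV:ineq} exceeds $(13-\sqrt{15})(\frac53\gamma+9)$ by at least
$$
\frac{41-10\sqrt{15}}{6}\,\gamma+47-11\sqrt{15},
$$
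which is positive because $\sqrt{15}<4$. Finally,
\[
2\pi\left(\tfrac53\gamma+9\right)=8\pi\left(\tfrac5{12}\gamma+\tfrac94\right)<8\pi(0.43\gamma+2.86).\qedhere
\]
\end{proof}

\section{The large genus limit}\label{sec:large}

We now replace the test function $|s|^2$ by $|s|^p$.

\begin{proposition}\label{prop:p}
Under the assumptions of Theorem~\ref{th:bundle}, for every $1<p\leqslant2$ one has
$$
\left(1-\frac{R}{N^p}\right)\lambda_1(\Sigma,g)\,\area(\Sigma,g)\leqslant\pi pd.
$$
\end{proposition}

\begin{proof}
We keep the normalizations of Section~\ref{sec:bundles}. Let $M$ be the maximum of $\int|s|^{2p}$ on the unit sphere of $H^0(L)$, and let $u=|s|^p$ for a maximizer $s$. Near a zero of $s$ of order $m$, the function $u$ is $|z|^{mp}$ times a smooth positive function. As $p>1$, we have $u\in C^1$ and $u^2\in C^2$. By~\eqref{eq:curvature} and~\eqref{eq:chain}, the identity
$$
\tfrac12\Delta_g(u^2)=2\pi pd\,u^2-2|\nabla u|^2
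$$
holds off the zeros, and so everywhere. Hence $\int|\nabla u|^2=\pi pd\,M$. H\"older's inequality gives $\int u\leqslant1$, and therefore
$$
\lambda_1(M-1)\leqslant\lambda_1\left(\int u^2-\Big(\int u\Big)^2\right)\leqslant\pi pd\,M.
$$

It remains to show that $M\geqslant N^p/R$. For $\varepsilon>0$ put $w=(\rho_L+\varepsilon)^{p-2}$. Let $\tau$ be the Bergman function of $H^0(L^2)$ for the weighted norm $(\int|t|^2w)^{1/2}$, so that $\int\tau w=R$. If $s$ is any section with $\|s\|=1$, then $|s|^2\leqslant\rho_L$, which implies $|s|^4w\leqslant|s|^{2p}$. Thus
$$
|s(x)|^4\leqslant\tau(x)\int|s|^4w\leqslant M\tau(x).
$$
Maximizing over $s$ gives $\rho_L^2\leqslant M\tau$, whence $\int\rho_L^2w\leqslant MR$. Let $\varepsilon\to0$. By monotone convergence and Jensen's inequality, $MR\geqslant\int\rho_L^p\geqslant N^p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:limit}]
Fix $1<p\leqslant2$ and $1/p<\alpha<1$, and use Lemma~\ref{lem:RR}(a) with $N=\ceil{\gamma^\alpha}$. As $\gamma\to\infty$, we have $d/\gamma\to1$ and $R/N^p\to0$. Proposition~\ref{prop:p} gives $\limsup\Lambda_1(\Sigma_\gamma)/\gamma\leqslant\pi p$. Letting $p\to1$ proves the upper bound.

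The lower bound is known. Let $X$ be a closed connected orientable hyperbolic surface with $\lambda_1(X)\geqslant\frac14$, and let $X_n$ be a uniformly random cover of degree $n$. Magee, Puder and van Handel~\cite[Theorem 1.2]{MPvH} proved that, with probability tending to one, $X_n$ is connected and $\lambda_1(X_n)\geqslant\frac14-o(1)$. Take for $X$ the Bolza surface, which has genus $2$ and $\lambda_1\approx3.84$; see~\cite{SU}. Then $X_n$ has genus $n+1$ and area $4\pi n$, so $\Lambda_1(\Sigma_{n+1})\geqslant(\pi-o(1))n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bodmann} B.~G. Bodmann, \emph{A lower bound for the Wehrl entropy of quantum spin with sharp high-spin asymptotics}, Comm. Math. Phys. \textbf{250} (2004), 287--300.

\bibitem{Bonifacio} J. Bonifacio, \emph{Bootstrapping closed hyperbolic surfaces}, J. High Energy Phys. (2022), no.~3, 093.

\bibitem{BLY} J.-P. Bourguignon, P. Li and S.-T. Yau, \emph{Upper bound for the first eigenvalue of algebraic submanifolds}, Comment. Math. Helv. \textbf{69} (1994), 199--207.

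\bibitem{Carlen} E.~A. Carlen, \emph{Some integral identities and inequalities for entire functions and their application to the coherent state transform}, J. Funct. Anal. \textbf{97} (1991), 231--249.

\bibitem{ESI} A. El Soufi and S. Ilias, \emph{Le volume conforme et ses applications d'apr\`es Li et Yau}, S\'eminaire de Th\'eorie Spectrale et G\'eom\'etrie, Institut Fourier, 1983--1984.

\bibitem{GH} P. Griffiths and J. Harris, \emph{Principles of Algebraic Geometry}, Wiley, 1978.

\bibitem{Hersch} J. Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris S\'er. A-B \textbf{270} (1970), A1645--A1648.

\bibitem{HM} W. Hide and M. Magee, \emph{Near optimal spectral gaps for hyperbolic surfaces}, Ann. of Math. \textbf{198} (2023), 791--824.

\bibitem{KV} M. Karpukhin and D. Vinokurov, \emph{The first eigenvalue of the Laplacian on orientable surfaces}, Math. Z. \textbf{301} (2022), 2733--2746; arXiv:2106.00627.

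\bibitem{KMP} P. Kravchuk, D. Maz\'a\v{c} and S. Pal, \emph{Automorphic spectra and the conformal bootstrap}, arXiv:2111.12716.

\bibitem{MPvH} M. Magee, D. Puder and R. van Handel, \emph{Strong convergence of uniformly random permutation representations of surface groups}, arXiv:2504.08988.

\bibitem{NS} S. Nayatani and T. Shoda, \emph{Metrics on a closed surface of genus two which maximize the first eigenvalue of the Laplacian}, C. R. Math. Acad. Sci. Paris \textbf{357} (2019), 84--98.

\bibitem{Ros3} A. Ros, \emph{On the first eigenvalue of the Laplacian on compact surfaces of genus three}, arXiv:2010.14857.

\bibitem{RosLarge} A. Ros, \emph{First eigenvalue of the Laplacian on compact surfaces for large genera}, arXiv:2211.15172.

\bibitem{SU} A. Strohmaier and V. Uski, \emph{An algorithm for the computation of eigenvalues, spectral zeta functions and zeta-determinants on hyperbolic surfaces}, Comm. Math. Phys. \textbf{317} (2013), 827--869.

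\bibitem{YY} P.~C. Yang and S.-T. Yau, \emph{Eigenvalues of the Laplacian of compact Riemann surfaces and minimal submanifolds}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{7} (1980), 55--63.

\end{thebibliography}

\end{document}
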